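# Tearing modes and the optimal Gevrey index for MHD boundary layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Yang proved that the MHD boundary layer system is well-posed in Gevrey classes of index at most 3/2. They asked for the optimal index and suggested that it might be 2. We show that it is 3/2: the nonlinear system exhibits norm inflation from every Gevrey class of larger index. The cause is a tearing instability at a simple zero of the magnetic field. In three dimensions the ill-posedness occurs for nowhere vanishing fields, even at the uniform field. Our construction is uniform in the Reynolds number, and it also shows that the Prandtl expansion for the full MHD equations can fail at every algebraic rate.

## 1. Introduction

Fix $\mu,\kappa>0$. For $\varepsilon\ge0$ put $\Delta_\varepsilon=\partial_y^2+\varepsilon\partial_x^2$. For periodic $x$ and $y>0$, consider

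$$
\begin{aligned}
&u_t+uu_x+vu_y-hh_x-gh_y+\varpi_x=\mu\Delta_\varepsilon u,\\
&\varepsilon(v_t+uv_x+vv_y-hg_x-gg_y-\mu\Delta_\varepsilon v)+\varpi_y=0,\\
&h_t+(vh-ug)_y=\kappa\Delta_\varepsilon h,\qquad u_x+v_y=h_x+g_y=0,\\
&u=v=h_y=g=0\quad\text{at }y=0.
\end{aligned}\tag{$S_\varepsilon$}
$$

For $\varepsilon>0$ this is the incompressible MHD system with viscosity $\mu\varepsilon$ and resistivity $\kappa\varepsilon$. The physical height is $\sqrt\varepsilon\,y$, the velocity is $(u,\sqrt\varepsilon v)$, and the field is $(h,\sqrt\varepsilon g)$. For $\varepsilon=0$ we take $\varpi=0$, which gives the MHD boundary layer system with constant outer flow.

### Known results

Suppose $h\ge\delta>0$. Liu, Xie and Yang [LXY1] proved that $(S_0)$ is locally well-posed in Sobolev spaces. They also justified the Prandtl expansion, with $L^\infty$ error $O(\varepsilon^{3/8-})$, for well-prepared data [LXY2]. Gao, Huang and Yao [GHY] extended the well-posedness to variable density. Li, Xu and Yang [LXuY] proved global existence near a uniform field.

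Without structural assumptions, Li and Yang [LY] proved local well-posedness in two and three dimensions for tangential Gevrey index $1<\sigma\le3/2$. Tan and Wu [TW] obtained global small solutions at index $3/2$.

The ill-posedness results that I know of, [LXY3] and [ZW], concern the linearized equations. They carry over the Prandtl instability of Gérard-Varet and Dormy [GD], whose growth rate at frequency $k$ is $k^{1/2}$. They require a degenerate zero of the field at a critical point of the velocity, and they bear only on $\sigma>2$.

Li and Yang posed the problem of finding the optimal index and suggested $\sigma=2$. The gap $[3/2,2]$ is also recorded in [TW].

### New results

Call real profiles $U_0,B_0$ *admissible* if the odd extension of $U_0$ and the even extension of $B_0$ are smooth and have Schwartz derivatives. Let $U,B$ solve $U_t=\mu U_{yy}$ and $B_t=\kappa B_{yy}$ with these extended data. Then $(u,v,h,g)=(U,0,B,0)$ solves $(S_\varepsilon)$ for every $\varepsilon$. We assume:

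**(H)** The profiles are admissible. The function $B_0$ has finitely many zeros $y_j$ in $[0,\infty)$, all positive and simple. At one of them at least, $|U_0'(y_j)|<|B_0'(y_j)|$.

Write $\langle y\rangle=1+y$ and $\rho=\langle y\rangle^{-1}$, and let $\|\cdot\|$ be the $L^2$ norm in the normal variable.

**Theorem 1.** *Assume (H). There are $c,T_0,k_0>0$ with the following property. Let $k\ge k_0$ and $k^{-2/3}(\log k)^2\le T\le T_0$. Suppose that either $\varepsilon=0$, or $U_0\equiv0$ and $0<\varepsilon\le k^{-5}$.*

*Then there are $t_*\in(0,T]$ and a solution of $(S_\varepsilon)$ on $[0,t_*]$, analytic and $2\pi/k$-periodic in $x$, whose deviation $\mathbf w=(u-U,\sqrt\varepsilon v,h-B,\sqrt\varepsilon g)$ satisfies:*

1. *$\mathbf w(0)=\operatorname{Re}(e^{ikx}\mathbf w_0(y))$, where $\mathbf w_0$ vanishes near $y=0$ and $\|\mathbf w_0\|_{H^m}\le C_m e^{-ck^{2/3}T}$ for every $m$.*
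2. *The coefficient $\widehat{\mathbf w}_k$ of $e^{ikx}$ obeys $\|\rho\,\widehat{\mathbf w}_k(t_*)\|\ge ck^{-7/3}$.*

*For $\varepsilon>0$ this is the unique strong solution. For $\varepsilon=0$, $\mathbf w$ is smooth and rapidly decreasing in $y$, and the bound in 1 holds for every Schwartz seminorm.*

Say that $f_n\to0$ in $G^\sigma$ if $\sum_K e^{R|K|^{1/\sigma}}\|\langle y\rangle^m\hat f_n(K,\cdot)\|_{H^m}\to0$ for all $R$ and $m$.

**Corollary 2 (the index 3/2 is optimal).** *Assume (H). There are times $t_n\to0$ and smooth, $x$-analytic solutions of $(S_0)$ on $[0,t_n]\times\mathbb T\times\mathbb R_+$ such that*

$$(u_n,h_n)(0)-(U_0,B_0)\to0\ \text{ in } G^\sigma\text{ for every }\sigma>\tfrac32,\qquad \|\partial_x^3(u_n,h_n)(t_n)\|_{L^2}\to\infty .$$

One example is $U_0=0$, $B_0=\delta(1-y^2)e^{-y^2}$ with any $\delta>0$. It has the zero outer flow used in [LY].

Another is $U_0=\tanh y$, $B_0=1-2e^{-y^2}$, which has the outer flow of [GHY]. So the sign condition on $h$ in [LXY1] and [GHY] cannot be dropped, even for constant density and a strictly monotone velocity.

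**Corollary 3 (failure of the Prandtl expansion).** *Assume (H) with $U_0=0$. For small $\varepsilon>0$ there are solutions of the full MHD system, without forcing, whose data are within $O(\varepsilon^N)$ of the shear layer in $H^m$ of the physical variables, for all $N,m$, and yet*

$$\|\mathbf w(t_\varepsilon)\|_{L^\infty}\ge|\log\varepsilon|^{-4}\qquad\text{at some times } t_\varepsilon\to0 .$$

*The same holds for three-dimensional MHD around the nowhere vanishing tangential field $(B,1)$.*

In the three-dimensional boundary layer system, $x\in\mathbb T^2$, the fields $u,h$ take values in $\mathbb R^2$, and

$$
\begin{aligned}
(\partial_t+u\cdot\nabla_x+v\partial_y-\mu\partial_y^2)u&=(h\cdot\nabla_x+g\partial_y)h,\\
(\partial_t+u\cdot\nabla_x+v\partial_y-\kappa\partial_y^2)h&=(h\cdot\nabla_x+g\partial_y)u .
\end{aligned}
$$

The divergence and boundary conditions are as before.

**Corollary 4 (three dimensions).** *Let $\mathbf U_0,\mathbf B_0$ be $\mathbb R^2$-valued admissible profiles with $\inf|\mathbf B_0|>0$. Suppose that $|\mathbf B_0\wedge\mathbf U_0'|<|\mathbf B_0\wedge\mathbf B_0'|$ at some point. Then the norm inflation of Corollary 2 occurs at $(\mathbf U_0,\mathbf B_0)$ for smooth solutions of the three-dimensional system. It also occurs at the constant state $u=0$, $h=(0,1)$.*

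**Scope.** Ill-posedness here means norm inflation, not nonexistence. As in [GD] and [ZW], $x$ is periodic; the energy estimates of [LY] are written for $x\in\mathbb R^{d-1}$. Corollary 3 excludes every algebraic rate of convergence in $L^\infty$, but not convergence itself.

### Method

The instability is the resistive tearing, or kink, mode known from matched asymptotics in plasma physics [FKR, C]. The Fourier treatment of its inner layer [P] and the threshold $|U'|=|B'|$ [CM] also come from that literature. Section 4 proves that the mode exists, for all $\mu,\kappa$, by reducing it to a self-adjoint problem.

The background depends on time, and the mode must be followed through almost $k^{2/3}$ e-foldings. Approximate solutions with polynomial errors do not suffice for this. We use instead a localized energy estimate (Section 3) and an invariant cone (Section 5).

The auxiliary function $\xi$ below is of the kind used in [DG, LY], and the operator $\partial_y+\alpha$ is borrowed from Ukai [U]. The nonlinear solution is a convergent series in the spirit of [G, GN].

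Throughout, $t\le1$ and $\varepsilon U=0$. Constants do not depend on $k$, $T$ or $\varepsilon$.

## 2. A formulation uniform in $\varepsilon$

Write $u=U+\Phi_y$, $v=-\Phi_x$, $h=B+\Psi_y$, $g=-\Psi_x$, with $\Phi=\Psi=0$ at $y=0$. With $\{\Phi,\Psi\}=\Phi_y\Psi_x-\Phi_x\Psi_y$, set

$$F_1=\{\Psi,\Psi_y\}-\{\Phi,\Phi_y\},\quad F_2=\sqrt\varepsilon\,(\{\Phi,\Phi_x\}-\{\Psi,\Psi_x\}),\quad G=-\{\Phi,\Psi\}.$$

Let $\phi,\psi$ be the coefficients of $e^{iKx}$ in $\Phi,\Psi$. Define

$$\alpha=\sqrt\varepsilon|K|,\quad \mathsf d=\partial_y+\alpha,\quad \Delta=\partial_y^2-\alpha^2,\quad L_\nu=\partial_t+iKU-\nu\Delta,$$

$$\mathcal Rf(y)=\alpha\int_y^\infty e^{-\alpha(y'-y)}f(y')\,dy' .$$

The operator $\mathcal R$ is a contraction for the norm $\|\langle y\rangle\cdot\|$, and $(\partial_y-\alpha)\mathcal Rf=-\alpha f$.

Our unknown is $w=(a,b)=(\mathsf d\phi,\mathsf d\psi)$. Thus $\phi=\int_0^ye^{-\alpha(y-y')}a(y')\,dy'$, and likewise for $\psi$. We solve

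$$
\begin{aligned}
L_\mu a-iKBb&=iK\big(U'\phi-B'\psi+2\mathcal R(B'\psi)\big)+f_1,& a|_{y=0}&=0,\\
L_\kappa b-iKBa&=iK(B'\phi-U'\psi)+f_2,& (b'-\alpha b)|_{y=0}&=0,
\end{aligned}\tag{2.1}
$$

where, taking coefficients of $e^{iKx}$,

$$f=\big(F_1-\mathcal R(F_1-i\operatorname{sgn}(K)F_2),\ \mathsf dG\big).\tag{2.2}$$

These equations imply $(S_\varepsilon)$. Indeed, the integrated induction equation is

$$L_\kappa\psi=iKB\phi+G.\tag{2.3}$$

Its residual is annihilated by $\mathsf d$ and vanishes at $y=0$, by the second line of (2.1). Hence (2.3) holds, and $\psi''(0)=0$.

If $\alpha=0$, the first line of (2.1) is the tangential momentum equation. If $\alpha>0$, then $U=0$. Apply $\partial_y-\alpha$ and use

$$(\partial_y-\alpha)\big(Bb-B'\psi+2\mathcal R(B'\psi)\big)=B\Delta\psi-B''\psi .\tag{2.4}$$

This gives the vorticity equation $L_\mu\Delta\phi=iK(B\Delta\psi-B''\psi)+F_1'-i\sqrt\varepsilon KF_2$, and therefore the existence of the pressure.

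Put $\|a\|_V=\|\langle y\rangle(a,a',\alpha a)\|$. Uniformly in $\alpha\ge0$,

$$
\begin{gathered}
\|\phi'\|^2+\|\alpha\phi\|^2=\|a\|^2,\qquad \|\rho\phi\|\le2\|\phi'\|,\qquad |\phi(y)|\le\int_0^y|a|,\\
\|\langle y\rangle(\phi',\alpha\phi)\|_\infty+\|\langle y\rangle(\phi'',\alpha\phi',\alpha^2\phi)\|\le C\|a\|_V .
\end{gathered}\tag{2.5}
$$

For the last line, write $\langle y\rangle=\langle y'\rangle+(y-y')$ in the formula for $\phi$. Young's inequality gives

$$\|\langle y\rangle\alpha\phi\|_\infty\le\|\langle y\rangle a\|_\infty+\|a\|_{L^1},\qquad \|\langle y\rangle\alpha^2\phi\|\le\|\langle y\rangle\alpha a\|+\|a\|.$$

The other terms follow from $\phi'=a-\alpha\phi$.

Denote the right side of (2.1) by $iK\mathcal Tw+f$. Since $U'$ and $B'$ decay rapidly,

$$\|\langle y\rangle\mathcal Tw\|\le C\|\rho w\|.\tag{2.6}$$

So for fixed $K$ and given $f$, (2.1) is a bounded perturbation of two heat equations. It is well-posed in $L^2$, with or without the weight $\langle y\rangle$. The energy computations below are made for strong solutions and extend by density.

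**Lemma 5.** *Two modes $w_1,w_2$ of frequencies $K_1,K_2$ contribute to (2.2) a term with*

$$\|\langle y\rangle f\|\le C\big(|K_1|\|\langle y\rangle w_1\|\|w_2\|_V+|K_2|\|\langle y\rangle w_2\|\|w_1\|_V\big).$$

*Proof.* Let $\nabla=(\partial_y,\sqrt\varepsilon\partial_x)$. It suffices to bound $F_1$, $F_2$ and $\nabla G$. Up to exchanging the indices, each is a sum of terms

$$\{\chi_1,\nabla\chi_2\}=iK_2\chi_1'\nabla\chi_2-iK_1\chi_1\nabla\chi_2',$$

where $\chi_i$ is one of the stream functions of $w_i$. Bound the two products by $\|\langle y\rangle\chi_1'\|_\infty\|\nabla\chi_2\|$ and $\|\chi_1\|_\infty\|\langle y\rangle\nabla\chi_2'\|$, and apply (2.5). ∎

## 3. Fast growth comes only from the zeros of $B$

Let $f=0$ and $K\ge1$. Adjoin to (2.1) a solution of

$$L_\kappa\xi=iK\phi,\qquad \xi|_{y=0}=0,\qquad \mathsf d\xi\in L^2,$$

with arbitrary initial value. It is constructed like $\psi$, from a Robin problem for $\mathsf d\xi$. Define $W=(p,q,r,\eta,\theta)$ by

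$$p=a-U'\xi,\quad q=\psi'-B'\xi,\quad r=\alpha\psi,\quad \eta=\xi',\quad\theta=\psi-B\xi .$$

Let $p_1=p-\alpha\phi$. Since $\alpha U=0$, we have $\|p_1\|\le\|p\|$. The heat equations for $U$ and $B$ give

$$
\begin{aligned}
L_\mu p&=iK\big(Bq+Br-B'\theta+2\mathcal R(B'\psi)\big)+2\mu U''\eta+(\mu-\kappa)U'\eta',\\
L_\kappa q&=iK(Bp_1-U'\theta)+2\kappa B''\eta,\\
L_\kappa r&=iKB\alpha\phi,\qquad L_\kappa\eta=iKp_1,\qquad L_\kappa\theta=2\kappa B'\eta .
\end{aligned}\tag{3.1}
$$

At $y=0$ we have $p=r=\theta=q'=\eta'=0$. Moreover,

$$q=\theta'+B\eta .\tag{3.2}$$

For $M\ge1$ set

$$
\begin{aligned}
E_M&=\|(p,q,r)\|^2+M^{-2}\|\eta\|^2+M^2\|\rho\theta\|^2,\\
\mathcal D_M&=\|(p',q',r')\|^2+M^{-2}\|\eta'\|^2+M^2\|\rho\theta'\|^2,
\end{aligned}
$$

and let $|W|=E_{K^{1/3}}^{1/2}$. By Hardy's inequality,

$$\|w\|\le CME_M^{1/2},\qquad\text{and}\qquad E_M^{1/2}\le CM\|w\|\ \text{ at any time when }\xi=0.\tag{3.3}$$

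**Lemma 6.** *Uniformly in $K$, $M$ and $\alpha$,*

$$\dot E_M+c\mathcal D_M\le C\Big(1+\frac KM\Big)E_M+CM\|\rho\eta\|E_M^{1/2}\le C\Big(\frac KM+M^2\Big)E_M .\tag{3.4}$$

*Proof.* We have the identity

$$\big\langle Bq+Br-B'\theta+2\mathcal R(B'\psi),\,p\big\rangle=\langle Bq-B'\theta,p_1\rangle+\langle Br,\alpha\phi\rangle .$$

It is trivial for $\alpha=0$. For $\alpha>0$ we have $p=\mathsf d\phi$, and it follows by integrating by parts, using (2.4) and $B\psi'-B'\psi=Bq-B'\theta$.

Consequently all terms containing $iKB$ cancel in the energy identity for $(p,q,r)$. The remaining terms containing $K$ satisfy

$$K|\langle B'\theta,p_1\rangle|+K|\langle U'\theta,q\rangle|+KM^{-2}|\langle p_1,\eta\rangle|\le C\frac KME_M .$$

Integrate $\langle U'\eta',p\rangle$ by parts. The sources containing $\eta$ then contribute at most

$$\tfrac\mu2\|p'\|^2+C\|\rho\eta\|^2+CM\|\rho\eta\|E_M^{1/2}.$$

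The weight in the $\theta$ estimate costs $\frac\kappa2M^2\|\rho\theta'\|^2+CE_M$. Both inequalities now follow from $\|\rho\eta\|\le ME_M^{1/2}$. ∎

For small $t$, the zeros $y_j$ continue to smooth curves $y_j(t)$ of zeros of $B$. Let $I_R(t)$ be the set of points within distance $RK^{-1/3}$ of some $y_j(t)$.

**Lemma 7.** *For each $\delta>0$ there are $C,R,K_\delta,t_\delta>0$ such that, for $K\ge K_\delta$ and $0\le t_1\le t\le t_\delta$,*

$$|W(t)|^2\le Ce^{2\delta K^{2/3}(t-t_1)}|W(t_1)|^2+C\int_{t_1}^te^{2\delta K^{2/3}(t-t')}\|\eta(t')\|_{L^2(I_R(t'))}^2\,dt' .$$

*Proof.* Take $M=\Lambda K^{1/3}$ with $\Lambda\ge1$. For any $Y$, we have $|B(t,y)|\ge c_Y\min_j|y-y_j(t)|$ on $[0,Y]$ when $t$ is small. Use (3.2) on $[0,Y]\setminus I_R$, and $\rho\le1/Y$ beyond $Y$. This gives

$$\|\rho\eta\|\le\|\eta\|_{L^2(I_R)}+\frac MYE_M^{1/2}+\frac{K^{1/3}}{c_YR}\big(E_M^{1/2}+M^{-1}\mathcal D_M^{1/2}\big).$$

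Insert this into (3.4) and absorb $\mathcal D_M$:

$$\dot E_M\le CK^{2/3}\Big(K^{-2/3}+\frac1\Lambda+\frac{\Lambda^2}Y+\frac\Lambda{c_YR}+\frac1{(c_YR)^2}\Big)E_M+C\Lambda K^{1/3}\|\eta\|_{L^2(I_R)}E_M^{1/2}.$$

Choose $\Lambda,Y,R,K_\delta$ large, in this order. Then $\dot E_M\le2\delta K^{2/3}E_M+C_\delta\|\eta\|_{L^2(I_R)}^2$. Since $E_M$ is comparable to $|W|^2$, Gronwall's lemma finishes the proof. ∎

## 4. The inner problem

Let $s,\beta\in\mathbb R$ with $\beta\ne0$, and put $\mathcal L_\nu=\partial_\tau+isz-\nu\partial_z^2$ for $z\in\mathbb R$. With $K=1$, $\alpha=0$, $U=sz$ and $B=\beta z$, equations (3.1) and (3.2) become

$$
\begin{aligned}
\mathcal L_\mu p&=i\beta(zq-\theta)+(\mu-\kappa)s\eta',&\qquad \mathcal L_\kappa q&=i\beta zp-is\theta,\\
\mathcal L_\kappa\eta&=ip,& \mathcal L_\kappa\theta&=2\kappa\beta\eta,
\end{aligned}\tag{4.1}
$$

$$q=\theta'+\beta z\eta .\tag{4.2}$$

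### A growing mode

**Proposition 8.** *If $|s|<|\beta|$, then (4.1)–(4.2) has a solution $e^{\gamma\tau}Z(z)$ with $\gamma>0$ and $Z\ne0$ in the Schwartz class.*

*Proof.* **Step 1: a self-adjoint problem.** For $\gamma>0$ and $\zeta\in\mathbb R$ put

$$D=\beta^2-s^2>0,\qquad c_0=\frac{s(\mu-\kappa)}{2D},\qquad A_\nu=\gamma+\nu\zeta^2,$$

$$\mathcal V=\frac{\beta^2A_\mu}{D^2}+\frac{c_0^2\zeta^4}{A_\kappa}-\frac{2\kappa}{A_\kappa^2}+\Big(\frac{4c_0\zeta}{A_\kappa}-\frac{2c_0\kappa\zeta^3}{A_\kappa^2}\Big).$$

Consider the quadratic form $\int(|\omega'|^2/A_\kappa+\mathcal V|\omega|^2)\,d\zeta$. Its domain does not depend on $\gamma$ and embeds compactly in $L^2(\mathbb R)$. Its lowest eigenvalue is continuous in $\gamma$.

That eigenvalue is positive for large $\gamma$, because

$$\mathcal V\ge\beta^2\gamma/D^2-2\kappa/\gamma^2-2|c_0|(\gamma\kappa)^{-1/2}.$$

It is negative for small $\gamma$. To see this, test with a fixed even $\omega\in C_c^\infty$ equal to 1 on $[-1,1]$. The term in parentheses is odd and contributes nothing. The term $-2\kappa\int\omega^2/A_\kappa^2$ tends to $-\infty$ as $\gamma\to0$, while the others stay bounded.

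Hence for some $\gamma>0$ there is a smooth real $\omega\ne0$ in the form domain with

$$-(\omega'/A_\kappa)'+\mathcal V\omega=0 .\tag{4.3}$$

**Step 2: decay.** As $|\zeta|\to\infty$ we have $A_\kappa\mathcal V\sim\nu_2^2\zeta^4$, where

$$\nu_2^2=\frac{\beta^2\mu\kappa}{D^2}+c_0^2=\frac{\mu\kappa}D+\nu_0^2,\qquad \nu_0=\frac{|s|(\mu+\kappa)}{2D}.$$

Fix $\nu_1\in(\nu_0,\nu_2)$ and let $\Xi=\min(\nu_1|\zeta|^3/3,n)$. Testing (4.3) with $e^{2\Xi}\omega$ gives

$$\int\frac{|(e^\Xi\omega)'|^2}{A_\kappa}+\Big(\mathcal V-\frac{\Xi'^2}{A_\kappa}\Big)e^{2\Xi}\omega^2=0 .$$

The coefficient in parentheses exceeds 1 outside a compact set independent of $n$. Let $n\to\infty$ and use (4.3) for higher derivatives. We find that $e^{-\chi}\omega$ is a Schwartz function, where

$$\chi=\frac sD\Big(\gamma\zeta+\frac{\mu+\kappa}6\zeta^3\Big).$$

**Step 3: stream functions.** Define the Schwartz functions

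$$P=\zeta e^{-\chi}\omega,\qquad Q=-\frac D\beta e^{-\chi}N,\qquad\text{where } N=\frac{\zeta\omega'-\omega-c_0\zeta^3\omega}{A_\kappa}.$$

Expanding and using (4.3) gives $N'+c_0\zeta^2N=\beta^2D^{-2}A_\mu\zeta\omega$. Also,

$$\chi'-sA_\kappa/D=sA_\mu/D-\chi'=c_0\zeta^2.$$

Therefore $\Omega=(\beta P+sQ)/D$ and $J=(\beta Q+sP)/D$ satisfy

$$A_\mu\Omega+Q'=0,\qquad \zeta A_\kappa J+\zeta P'-2P=0,\tag{4.4}$$

with $P=\beta\Omega-sJ$ and $Q=\beta J-s\Omega$.

Let $\phi,\psi$ decay rapidly as $z\to-\infty$ and satisfy $\phi''=\int e^{i\zeta z}\Omega\,d\zeta$ and $\psi''=\int e^{i\zeta z}J\,d\zeta$. We claim that

$$(\gamma+isz-\mu\partial_z^2)\phi'=is\phi+i\beta(z\psi'-\psi),\qquad(\gamma+isz-\kappa\partial_z^2)\psi=i\beta z\phi .\tag{4.5}$$

Indeed, (4.4) is the Fourier transform of the first derivative of the first equation and of the third derivative of the second. So the residuals are polynomials. They vanish at $-\infty$, hence identically.

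**Step 4: the unknowns of (4.1).** As $z\to+\infty$, $\phi$ and $\psi$ are affine up to rapidly decaying terms. Compare powers of $z$ in the second equation of (4.5). For some constant $\xi_\infty$, and up to such terms,

$$\psi=\beta z\xi_\infty,\qquad i\phi=(\gamma+isz)\xi_\infty .$$

The operator $\gamma+isz-\kappa\partial_z^2$ maps the Schwartz class onto itself. On the Fourier side, a right inverse is

$$\hat f\mapsto\int_0^\infty \exp\Big(-\int_0^\tau A_\kappa(\zeta+s\tau')\,d\tau'\Big)\hat f(\zeta+s\tau)\,d\tau .$$

Thus $(\gamma+isz-\kappa\partial_z^2)\xi=i\phi$ has a solution equal to a smooth step from $0$ to $\xi_\infty$ plus a Schwartz function. Then

$$Z=(p,q,\eta,\theta)=(\phi'-s\xi,\ \psi'-\beta\xi,\ \xi',\ \psi-\beta z\xi)$$

is Schwartz. The computation giving (3.1) shows that $e^{\gamma\tau}Z$ solves (4.1)–(4.2). If $Z=0$, then $\xi=\phi=\psi=0$, which contradicts $P\neq0$. ∎

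### The inner semigroup

The only unbounded coefficient in (4.1) is $iz$ times a real symmetric matrix. It drops out of energy identities pointwise. Truncating $z$ and passing to a weak limit gives a solution in $L^\infty_\tau L^2\cap L^2_\tau H^1$, locally in time, for all $L^2$ data. Spatial cutoffs give the energy identity for every solution in this class, and hence uniqueness and continuity in $L^2$.

The constraint (4.2) is preserved. Indeed $\mathcal L_\kappa(q-\theta'-\beta z\eta)=0$, and this is a transport equation on the Fourier side.

Take one copy of (4.1)–(4.2) for each zero of $B_0$, with $(s,\beta)=(U_0'(y_j),B_0'(y_j))$. We obtain a strongly continuous semigroup $S(\tau)$ on the closed subspace $\mathcal H\subset\bigoplus_jL^2(\mathbb R)^4$ defined by (4.2). Smooth compactly supported elements are dense in $\mathcal H$: cut off and then mollify $p,\eta,\theta$, and define $q$ by (4.2).

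Let $E=\|(p,q)\|^2+\Lambda^{-2}\|\eta\|^2+\Lambda^2\|\theta\|^2$, and let $\mathcal D$ be the same expression for the derivatives. As in Lemma 6, but with no weight and no $U'',B''$ terms,

$$\dot E+c\mathcal D\le C\Lambda^{-1}E+C\Lambda\|\eta\|E^{1/2}.$$

By (4.2), $\|\eta\|_{L^2(|z|>R)}\le C(\|q\|+\|\theta'\|)/R$. So for each $\delta>0$ there is $R$ such that

$$\|S(\tau)Z\|\le C_\delta e^{\delta\tau}\big(\|Z\|+\|\eta\|_{L^2((0,\tau)\times(-R,R))}\big).$$

The map $Z\mapsto\eta|_{(0,\tau)\times(-R,R)}$ is compact, by the Aubin–Lions lemma. Hence $S(\tau)$ maps the unit ball into finitely many balls of radius $3C_\delta e^{\delta\tau}$.

We use Nussbaum's theorem [N] in the following form. If the $n$-th power of a bounded operator maps the unit ball into finitely many balls of radius $Cr^n$ for every $n$, then its spectrum outside the closed disc of radius $r$ consists of isolated eigenvalues of finite algebraic multiplicity. This applies to $S(1)$ with every $r>1$.

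By (H) and Proposition 8, the spectral radius of $S(1)$ is $e^\Gamma$ with $\Gamma>0$. Let $\Pi$ be the Riesz projection for the eigenvalues of modulus $e^\Gamma$. It is nonzero, has finite rank, and commutes with $S(\tau)$. There are $0.95\Gamma\le\gamma_1<\gamma_2<\Gamma$ such that

$$\|S(\tau)\|\le Ce^{1.05\Gamma\tau},\quad \|S(\tau)(1-\Pi)\|\le Ce^{\gamma_1\tau},\quad\|S(\tau)\Pi Z\|\ge ce^{\gamma_2\tau}\|\Pi Z\| .\tag{4.6}$$

Extend $\Pi$ by zero on $\mathcal H^\perp$.

## 5. Linear growth around the evolving shear layer

Fix a small $d_0>0$. Define $\mathcal JW(t)\in\bigoplus_jL^2(\mathbb R)^4$ to have $j$-th component

$$K^{-1/6}e^{iK\int_0^tU(t',y_j(t'))dt'}\,(p,q,K^{-1/3}\eta,K^{1/3}\theta)\big(t,y_j(t)+K^{-1/3}z\big)$$

for $|z|\le d_0K^{1/3}$, and zero elsewhere. Then $\|\mathcal JW\|+\|\Pi\mathcal JW\|\le C_0|W|$.

**Lemma 9.** *There is $C_1$ with the following property. Consider a sequence of solutions as in Section 3, starting at times $t_1\to0$, with $K\to\infty$, $\alpha\le1/K$ and $|W(t_1)|=1$. Write $W[\tau]=W(t_1+K^{-2/3}\tau)$. Along a subsequence there is $Z\in\mathcal H$ with $\|Z\|\le C_0$ such that, for every $\tau\ge0$,*

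$$\Pi\mathcal JW[\tau]\to S(\tau)\Pi Z,\qquad\limsup|W[\tau]|\le C_1\big(e^{\gamma_1\tau}+\|S(\tau)\Pi Z\|\big).\tag{5.1}$$

*Proof.* Apply (3.4) with $M=K^{1/3}$. On bounded $\tau$-intervals, $|W|$ is bounded, and $\mathcal JW$ is bounded in $L^\infty_\tau L^2$ and in $L^2_\tau H^1(|z|<d_0K^{1/3})$.

Rescale (3.1) and (3.2). Locally uniformly in $(\tau,z)$,

$$K^{1/3}\big(U-U(t,y_j(t))\big)\to sz,\quad K^{1/3}B\to\beta z,\quad U'\to s,\quad B'\to\beta .$$

The terms with $U''$, $B''$ and the drift $\dot y_j\partial_z$ carry a factor $K^{-1/3}$.

Next consider the terms involving $\alpha$. Since $\|w\|\le CK^{1/3}$,

$$\|\rho r\|+\|\rho\alpha\phi\|+K^{1/3}\|\mathcal R(B'\psi)\|_\infty\le C\alpha K^{1/3}\|w\|\le CK^{-1/3}.$$

So these terms tend to zero in $L^2_{\rm loc}$ after rescaling.

In particular $\partial_\tau\mathcal JW$ is bounded in $L^2_\tau H^{-1}_{\rm loc}$. By Aubin–Lions and Arzelà–Ascoli, a subsequence converges strongly in $L^2_{\rm loc}([0,\infty)\times\mathbb R)$ and weakly in $L^2$ at each $\tau$. The limit solves (4.1)–(4.2) in the uniqueness class, so it equals $S(\tau)Z$ for some $Z\in\mathcal H$. Since $\Pi$ has finite rank, the first claim follows.

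Lemma 7 with $\delta=\Gamma/2$ now gives

$$\limsup|W[\tau]|^2\le Ce^{\Gamma\tau}+C\int_0^\tau e^{\Gamma(\tau-\tau')}\|S(\tau')Z\|^2\,d\tau' .$$

By (4.6), $\|S(\tau')Z\|\le Ce^{\gamma_1\tau'}+Ce^{-\gamma_2(\tau-\tau')}\|S(\tau)\Pi Z\|$. Integrating proves the second claim. ∎

**Proposition 10.** *There are $T_0,k_0,C$ such that, for $k,T,\varepsilon$ as in Theorem 1, the following hold for (2.1) with $f=0$.*

*(i) If $n\ge2$, $|K|\le nk$ and $0\le t_1\le t\le T_0$, then*

$$\|w(t)\|\le Ck^{2/3}e^{0.88\Gamma nk^{2/3}(t-t_1)}\|w(t_1)\| .$$

*(ii) For $K=k$ there is a solution with*

$$\sup_{t\le T}\|\rho w(t)\|\ge e^{0.94\Gamma k^{2/3}T}.$$

*Its initial value vanishes near $y=0$, and each of its Schwartz seminorms is bounded by a power of $k$.*

*Proof of (i).* By conjugation we may take $K\ge0$. By (4.6), we can fix $\tau_0$ so that the right side of the inequality in (5.1) at $\tau_0$ is always less than $e^{1.1\Gamma\tau_0}$. Then

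$$|W(t_1+K^{-2/3}\tau_0)|\le e^{1.1\Gamma\tau_0}|W(t_1)|$$

whenever $K\ge K_0$, $\alpha\le1/K$ and $t_1$ is small. Otherwise a sequence of counterexamples would contradict Lemma 9.

Start with $\xi(t_1)=0$, iterate, and use (3.4) on the last incomplete step. With (3.3) we get

$$\|w(t)\|\le CK^{2/3}e^{1.1\Gamma K^{2/3}(t-t_1)}\|w(t_1)\| .\tag{5.2}$$

For large $n$ we use instead (3.4) with $M=\Lambda k^{1/3}$, which holds for all $\alpha$. It gives

$$\dot E_M\le C(n/\Lambda+\Lambda^2)k^{2/3}E_M\le\Gamma nk^{2/3}E_M\qquad(n>n_0),$$

once $\Lambda$ and then $n_0$ are fixed large. By (3.3), this proves (i) for $n>n_0$ and $K\ge K_0$.

For $2\le n\le n_0$ and $K\ge K_0$, the condition $\varepsilon\le k^{-5}$ ensures $\alpha\le1/K$ when $k$ is large. So (5.2) applies, and $1.1\,n^{2/3}\le0.88\,n$. For $K<K_0$, (i) follows directly from (2.6).

*Proof of (ii).* **Initial data.** Choose a smooth compactly supported $Z_0=(p^j,q^j,\eta^j,\theta^j)_j\in\mathcal H$ with $\Pi Z_0\ne0$. Put

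$$(\tilde p,\tilde\eta,\tilde\theta)(y)=\sum_j(K^{1/6}p^j,K^{1/2}\eta^j,K^{-1/6}\theta^j)\big(K^{1/3}(y-y_j)\big).$$

At $t=0$ prescribe $\mathsf d\xi=\tilde\eta$, $a=\tilde p+U_0'\xi$ and $\psi=\tilde\theta+B_0\xi$. Then $b=\mathsf d\tilde\theta+B_0\tilde\eta+B_0'\xi$, so $w(0)$ has the stated properties. Also

$$p=\tilde p,\quad\theta=\tilde\theta,\quad\eta=\tilde\eta-\alpha\xi,\quad q=\tilde\theta'+B_0\eta,\quad r=\alpha\tilde\theta+B_0\alpha\xi,$$

and $\|\alpha\xi\|\le\alpha^{1/2}\|\tilde\eta\|_{L^1}\le CK^{-1/3}$. Hence $|W(0)|\le C$ and $\mathcal JW(0)\to Z_0$ as $K\to\infty$.

We can therefore fix $\Theta\ge3C_1$ such that, for large $K$, $W(0)$ lies in the cone

$$|W|\le\Theta\|\Pi\mathcal JW\| .\tag{5.3}$$

**Invariance of the cone.** Suppose that the sequence in Lemma 9 satisfies (5.3) at $t_1$. Then $\|\Pi Z\|\ge1/\Theta$. By (4.6) there is $\tau_1$, independent of the sequence, with

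$$\|S(\tau_1)\Pi Z\|\ge(1+2C_0)e^{\gamma_1\tau_1}.$$

Now (5.1) gives

$$\limsup|W[\tau_1]|\le2C_1\lim\|\Pi\mathcal JW[\tau_1]\|,\qquad\liminf|W[\tau_1]|\ge2e^{\gamma_1\tau_1}.$$

Argue by contradiction as before. For large $K$ and small $t_1$, a time step of length $K^{-2/3}\tau_1$ preserves (5.3) and multiplies $|W|$ by at least $e^{\gamma_1\tau_1}$. Iterate, and use (3.4) to compare an intermediate time with the next step. This yields

$$|W(T)|\ge ce^{0.95\Gamma K^{2/3}T}.\tag{5.4}$$

**Return to $w$.** Energy estimates for $w$, $\xi$ and $\eta$ give

$$\tfrac d{dt}\|w\|\le CK\|\rho w\|,\quad \tfrac d{dt}\|\rho\xi\|\le C\|\rho\xi\|+CK\|w\|,\quad\tfrac d{dt}\|\eta\|\le CK(\|w\|+\|\rho\xi\|).$$

Since $|W|\le CK^{1/3}(\|w\|+\|\eta\|)$, it follows that

$$|W(T)|\le K^C\big(1+\sup_{t\le T}\|\rho w(t)\|\big).$$

Combine this with (5.4) and $k^{2/3}T\ge(\log k)^2$. ∎

## 6. Proof of Theorem 1

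### The leading term

Let $w$ be the solution in Proposition 10(ii). Choose $t_*\in[0,T]$ maximizing $e^{-0.92\Gamma k^{2/3}t}\|\rho w(t)\|$. The maximum is at least $e^{0.02\Gamma k^{2/3}T}$, so $t_*>0$.

Set $\lambda=0.9\Gamma k^{2/3}$ and $A=\vartheta k^{-7/3}$, with $\vartheta>0$ small and fixed below. Let $w_{1,1}=Aw/\|\rho w(t_*)\|$. Then

$$\|\rho w_{1,1}(t_*)\|=A,\qquad\|\rho w_{1,1}(t)\|\le Ae^{-0.92\Gamma k^{2/3}(t_*-t)}\quad(t\le t_*).\tag{6.1}$$

For every Schwartz seminorm $[\,\cdot\,]$,

$$e^{\lambda t_*}[w_{1,1}(0)]\le CAe^{-0.01\Gamma k^{2/3}T}.\tag{6.2}$$

### Weighted estimates

For $n\ge1$ define

$$\|f\|_n=\|e^{n\lambda(t_*-t)}f\|_{L^2((0,t_*)\times\mathbb R_+)},\qquad X_n(w)=nk\|\langle y\rangle w\|_n+\sup_{t\le t_*}e^{n\lambda(t_*-t)}\|w(t)\|_V .$$

We claim that every solution of (2.1) with $|K|\le nk$ satisfies

$$X_n(w)\le Ck^{1/3}\big(nk\|\rho w\|_n+\|\langle y\rangle f\|_n\big)+Cnk\,e^{n\lambda t_*}\|w(0)\|_V .\tag{6.3}$$

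The terms with $iKU$ and $iKB$ on the left of (2.1) are skew, and the Robin term is dissipative. So (2.6) gives

$$\tfrac d{dt}\|\langle y\rangle w\|\le C\|\langle y\rangle w\|+Cnk\|\rho w\|+\|\langle y\rangle f\| .$$

Young's inequality in time gains a factor $C/(n\lambda)$ on the sources. As $k/\lambda\le Ck^{1/3}$, this bounds the first part of $X_n$.

For the second part, write (2.1) as $w_t-\operatorname{diag}(\mu,\kappa)\Delta w+w=\tilde f$, where $\|\langle y\rangle\tilde f\|\le Cnk\|\langle y\rangle w\|+\|\langle y\rangle f\|$. Pair with $\langle y\rangle^2w_t$. The quantity

$$\mathcal Q=\|\langle y\rangle w\|^2+\mu\|\langle y\rangle(a',\alpha a)\|^2+\kappa\|\langle y\rangle(b',\alpha b)\|^2+\kappa\alpha|b(t,0)|^2$$

is comparable to $\|w\|_V^2$ and obeys $\dot{\mathcal Q}\le C\mathcal Q+C\|\langle y\rangle\tilde f\|^2$. Gronwall's lemma completes the proof of (6.3).

By (6.1), $\|\rho w_{1,1}\|_1\le CAk^{-1/3}$. Thus (6.2) and (6.3) give

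$$X_1(w_{1,1})\le CkA=C\vartheta k^{-4/3}.\tag{6.4}$$

Now let $n\ge2$ and $w(0)=0$. The weight $n\lambda$ exceeds the rate in Proposition 10(i) by $0.02\Gamma nk^{2/3}$. Duhamel's formula therefore gives $\|w\|_n\le Cn^{-1}\|f\|_n$. Insert this in (6.3), and also apply Cauchy–Schwarz to Duhamel's formula at $t_*$. We obtain

$$X_n(w)\le Ck^{4/3}\|\langle y\rangle f\|_n,\qquad\|w(t_*)\|\le Ck^{1/3}\|f\|_n .\tag{6.5}$$

These constants do not depend on $n$.

### The series

We construct the solution of (2.1)–(2.2) as

$$\sum_{n\ge1}\ \sum_{|m|\le n}w_{n,m}(t,y)e^{imkx},\qquad w_{1,-1}=\overline{w_{1,1}},\quad w_{1,0}=0 .$$

For $n\ge2$, let $w_{n,m}$ solve (2.1) with $K=mk$, zero data and source $f_{n,m}$. Here $f_{n,m}$ collects the contributions to (2.2) at frequency $mk$ from pairs of terms whose orders add up to $n$.

Put $x_n=\sum_mX_n(w_{n,m})$ and $\mathsf f_n=\sum_m\|\langle y\rangle f_{n,m}\|_n$. Lemma 5 and (6.5) give

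$$\mathsf f_n\le C\sum_{i=1}^{n-1}x_ix_{n-i},\qquad x_n\le Ck^{4/3}\mathsf f_n .$$

The Catalan numbers majorize this recursion and are at most $4^n$. With (6.4) we get

$$x_n\le Ck^{-4/3}(C\vartheta)^n,\qquad\mathsf f_n\le Ck^{-8/3}(C\vartheta)^n .$$

For small $\vartheta$, the series and its sources converge absolutely, even for $|\operatorname{Im}x|\le1/k$. The sum gives a real, $x$-analytic solution of $(S_\varepsilon)$ on $[0,t_*]$.

Only the terms with $n=1$ contribute at $t=0$. They give $\mathbf w_0=2(\phi',-i\alpha\phi,\psi',-i\alpha\psi)$, where $\phi,\psi$ belong to $w_{1,1}(0)$. These functions vanish near $y=0$, so the first identity in (2.5) applies to all their derivatives. Assertion 1 now follows from (6.2).

By (6.5), for small $\vartheta$,

$$\sum_{n\ge2}\|w_{n,1}(t_*)\|\le C\vartheta^2k^{-7/3}\le A/2 .$$

Hence the mode $(a,b)$ at frequency $k$ has $\|\rho(a,b)(t_*)\|\ge A/2$. Since $a=\hat u_k+i\sqrt\varepsilon\hat v_k$ and $b=\hat h_k+i\sqrt\varepsilon\hat g_k$, assertion 2 follows.

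### Regularity

For $\varepsilon>0$, the estimates above and $L^2$ regularity for the heat equation give $\mathbf w\in L^\infty H^1\cap L^2H^2$. This is the usual uniqueness class for two-dimensional MHD.

For $\varepsilon=0$, put $\tilde u=u-U$ and $\tilde h=h-B$. All their $x$-derivatives are bounded in $V$, so $v$ and $g$ are bounded with all their $x$-derivatives. The equations are

$$
\begin{aligned}
(\partial_t+u\partial_x+v\partial_y-\mu\partial_y^2)\tilde u-(h\partial_x+g\partial_y)\tilde h&=gB'-vU',\\
(\partial_t+u\partial_x+v\partial_y-\kappa\partial_y^2)\tilde h-(h\partial_x+g\partial_y)\tilde u&=gU'-vB'.
\end{aligned}\tag{6.6}
$$

The data vanish near the wall, and $v,g$ at height $y$ depend only on lower heights. So the compatibility conditions hold to all orders. Parabolic regularity in $(t,y)$, applied repeatedly to all $x$-derivatives, gives bounds in every $H^m$.

The right sides of (6.6) decay rapidly, and the first-order part is symmetric. The $L^2$ estimate therefore holds with any polynomial weight. Interpolation gives rapid decay of all derivatives. ∎

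## 7. Proofs of the corollaries

**Corollary 2.** Take $\varepsilon=0$, integers $k\to\infty$, and $T=1/\log k$. For $\sigma>3/2$, each $G^\sigma$ seminorm of the initial perturbation is at most

$$C\exp\big(Rk^{1/\sigma}-ck^{2/3}/\log k\big)\to0 .$$

On the other hand, $\|\partial_x^3(u,h)(t_*)\|_{L^2}\ge ck^{3-7/3}\to\infty$. ∎

**Corollary 3.** Take $k=\lceil|\log\varepsilon|^{5/3}\rceil$ and $T=|\log\varepsilon|^{-1/18}$. In the physical variables, the initial perturbation has $H^m$ norm at most

$$C_m\varepsilon^{-m/2}\exp(-c|\log\varepsilon|^{19/18}).$$

This is $O(\varepsilon^N)$ for all $N$. Since $\|\rho\|=1$, we have

$$\|\mathbf w(t_*)\|_\infty\ge ck^{-7/3}\ge|\log\varepsilon|^{-4}$$

for small $\varepsilon$. Adding a constant field in a third direction, on which nothing depends, turns a planar solution into a three-dimensional one. ∎

**Corollary 4.** Regard $\arg\mathbf B_0$ as a smooth map from $[0,\infty)$ to $\mathbb R/\pi\mathbb Z$. Let $\Sigma$ consist of its critical values together with its values at $0$ and $\infty$. The set $\Sigma$ is closed, and it is null by Sard's theorem.

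The assumed inequality holds on an interval, and there $\arg\mathbf B_0$ has nonzero derivative. So that interval contains a point $\bar y$ such that $\arg\mathbf B_0(\bar y)\notin\Sigma$ and $\mathbf B_0(\bar y)$ is orthogonal to some $\mathbf n\in\mathbb Z^2\setminus\{0\}$.

Let $e=\mathbf n/|\mathbf n|$. Then $e\cdot\mathbf B_0$ has finitely many zeros, all positive and simple. At the zero $\bar y$ we have $|e\cdot\mathbf U_0'|<|e\cdot\mathbf B_0'|$. Thus $(e\cdot\mathbf U_0,e\cdot\mathbf B_0)$ satisfies (H).

For solutions depending only on $(t,e\cdot x,y)$, the components along $e$ solve $(S_0)$. Take them from Theorem 1, with $k\in|\mathbf n|\mathbb N$ and $T=1/\log k$.

The perturbations of the transverse components solve (6.6), with these known coefficients and with the transverse profiles on the right. This is a linear symmetric hyperbolic-parabolic system with smooth bounded coefficients, and $v=g=0$ at the wall. With zero data it satisfies all compatibility conditions, so it has a smooth solution on $[0,t_*]$. The estimates in the proof of Corollary 2 now give the first assertion.

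For the second, apply the first to $\mathbf U_0=0$ and $\mathbf B_0=(\delta(1-y^2)e^{-y^2},1)$, and take a diagonal sequence as $\delta\to0$. ∎

## References

- [C] B. Coppi, R. Galvão, R. Pellat, M. Rosenbluth, P. Rutherford, Resistive internal kink modes, *Sov. J. Plasma Phys.* 2 (1976).
- [CM] X. L. Chen, P. J. Morrison, Resistive tearing instability with equilibrium shear flow, *Phys. Fluids B* 2 (1990), 495; The effect of viscosity on the resistive tearing mode with the presence of shear flow, ibid., 2575.
- [DG] H. Dietert, D. Gérard-Varet, Well-posedness of the Prandtl equations without any structural assumption, *Ann. PDE* 5 (2019).
- [FKR] H. Furth, J. Killeen, M. Rosenbluth, Finite-resistivity instabilities of a sheet pinch, *Phys. Fluids* 6 (1963).
- [G] E. Grenier, On the nonlinear instability of Euler and Prandtl equations, *Comm. Pure Appl. Math.* 53 (2000).
- [GD] D. Gérard-Varet, E. Dormy, On the ill-posedness of the Prandtl equation, *J. Amer. Math. Soc.* 23 (2010).
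- [GHY] J. Gao, D. Huang, Z. Yao, Boundary layer problems for the two-dimensional inhomogeneous incompressible magnetohydrodynamics equations, arXiv:1810.11258.
- [GN] E. Grenier, T. Nguyen, $L^\infty$ instability of Prandtl layers, *Ann. PDE* 5 (2019).
- [LXuY] W.-X. Li, Z. Xu, A. Yang, Global well-posedness of the MHD boundary layer equations in the Sobolev space, arXiv:2409.11009.
- [LXY1] C.-J. Liu, F. Xie, T. Yang, MHD boundary layers theory in Sobolev spaces without monotonicity I, *Comm. Pure Appl. Math.* 72 (2019).
- [LXY2] C.-J. Liu, F. Xie, T. Yang, Justification of Prandtl ansatz for MHD boundary layer, *SIAM J. Math. Anal.* 51 (2019).
- [LXY3] C.-J. Liu, F. Xie, T. Yang, A note on the ill-posedness of shear flow for the MHD boundary layer equations, *Sci. China Math.* 61 (2018).
- [LY] W.-X. Li, T. Yang, Well-posedness of the MHD boundary layer system in Gevrey function space without structural assumption, *SIAM J. Math. Anal.* 53 (2021); arXiv:2009.06513.
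- [N] R. Nussbaum, The radius of the essential spectrum, *Duke Math. J.* 37 (1970).
- [P] F. Porcelli, Viscous resistive magnetic reconnection, *Phys. Fluids* 30 (1987).
- [TW] Z. Tan, Z. Wu, Global small solutions of MHD boundary layer equations in Gevrey function space, arXiv:2209.10186.
- [U] S. Ukai, A solution formula for the Stokes equation in $\mathbb R^n_+$, *Comm. Pure Appl. Math.* 40 (1987).
- [ZW] M. Zhang, Z. Wu, Linear ill-posedness of three-dimensional MHD boundary layer equations, arXiv:2609.14532.
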